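\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\Mass}{\mathbf M}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bn}{\overline\nabla}
\newcommand{\av}[1]{[\,#1\,]}

\title[An isoperimetric comparison theorem]{An isoperimetric comparison theorem in Cartan--Hadamard manifolds with log-convex density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the anti-Gaussian space is the sharp isoperimetric model for all uniformly log-convex densities on $\R^n$, with no symmetry assumption. We also establish a sharp weighted filling inequality, with rigidity, for integral cycles of dimension at least two and arbitrary codimension in Cartan--Hadamard manifolds with density. Both results come from a sharp area bound for closed submanifolds of bounded weighted mean curvature, which applies in particular to immersed $\lambda$-self-expanders.
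\end{abstract}

\maketitle

\section{Introduction}

Round spheres solve the Euclidean isoperimetric problem, and by Alexandrov's theorem \cite{Al} they are its only connected embedded critical points. Both statements have counterparts for manifolds with density. Given a function $\psi$ on a Riemannian manifold $M$, set
\[
\Vol_\psi(E)=\int_E e^{\psi},\qquad \Area_\psi(\Sigma)=\int_\Sigma e^{\psi}.
\]
The density $e^\psi$ is called log-convex if $\psi$ is convex. The basic example is the anti-Gaussian density $e^{\kappa|x|^2/2}$ on $\R^n$, $\kappa>0$. Borell \cite{Bo} proved that its isoperimetric regions are centered balls; see also \cite{RCBM}. Chambers \cite{Ch} showed that centered balls are isoperimetric for every smooth radial log-convex density, and Silini \cite{Si} treated hyperbolic space.

The critical points of this problem have constant weighted mean curvature. For $\psi=|x|^2/4$ they are the $\lambda$-self-expanders, $H+\frac12\langle x,\nu\rangle=\lambda$. Building on Brendle's work \cite{Br}, Bai and Xia \cite{BX} and, independently, Johne and Silini \cite{JS} proved that closed embedded $\lambda$-self-expanders are centered spheres. They obtained the same rigidity for a class of radial densities.

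All these results concern hypersurfaces, and all use the radial structure of the space and of the density. On the log-concave side, symmetry is not needed. The theorem of Bakry and Ledoux \cite{BL} says that a probability measure which is more log-concave than the Gaussian satisfies the Gaussian isoperimetric inequality. Kolesnikov and Zhdanov \cite{KZ} sought a log-convex version of this theorem and obtained a comparison for product measures. Our first result gives the sharp counterpart for all uniformly log-convex densities.

\begin{theorem}\label{thm1}
Let $n\ge2$ and $\kappa>0$. Let $\psi\in C^\infty(\R^n)$ satisfy
\[
\bn^2\psi\ge\kappa\,\mathrm{Id},\qquad \min\psi=\psi(0)=0 .
\]
If $E$ is a set of locally finite perimeter and $\Vol_\psi(E)=\int_{B_R}e^{\kappa|x|^2/2}dx$ with $0<R<\infty$, then
\[
\Area_\psi(\partial^*E)\ge|\Sp^{n-1}|\,R^{n-1}e^{\kappa R^2/2}.
\]
Equality holds if and only if $E=B_R$ up to a null set and $\psi=\kappa|x|^2/2$ on $B_R$.
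\end{theorem}

The comparison extends to curved spaces, to other model densities and to higher codimension. Fix $k\ge0$ and put
\[
s(r)=\frac{\sinh kr}{k}\quad(s(r)=r\text{ if }k=0),\qquad c=s',\qquad L(r)=\int_0^r s .
\]
We consider a manifold $(M^n,g)$ with density $e^\psi$, where $\psi=\Phi(U)$, under the following conditions.
\begin{itemize}
\item[(C1)] $M$ is complete and simply connected, with sectional curvature at most $-k^2$.
\item[(C2)] $U\in C^\infty(M)$ satisfies $\bn^2U\ge(1+k^2U)g$, and $\min U=U(o)=0$ for some $o\in M$.
\item[(C3)] $\Phi\in C^2([0,\infty))$, and $\Phi'$ is nondecreasing, convex, and positive on $(0,\infty)$.
\end{itemize}
For $k=0$ and $\Phi(t)=\kappa t$, these say that $M$ is a Cartan--Hadamard manifold, $\bn^2\psi\ge\kappa g$ and $\min\psi=0$. More examples are listed in Appendix~\ref{app}.

The model is the space form of curvature $-k^2$ with the radial density $e^{w(r)}$, $w=\Phi\circ L$. Its centered $m$-spheres have weighted area, enclosed weighted volume and weighted mean curvature
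\[
A(R)=|\Sp^m|\,s(R)^me^{w(R)},\qquad V(R)=\int_0^RA,\qquad h(R)=\frac{A'(R)}{A(R)}=m\frac{c(R)}{s(R)}+w'(R).
\]
The ratio $q=V/A$ has a unique maximum point $R_*$ (Lemma~\ref{model}). Define $J(0)=0$ and
\[
J(a)=\begin{cases}V(R),&a=A(R),\ 0<R\le R_*,\\ q(R_*)\,a,&a\ge A(R_*).\end{cases}
\]
All currents below are integral and have compact support. We write
\[
\Mass_\psi(T)=\int e^\psi\,d\|T\|,\qquad \Fill_\psi(T)=\inf\{\Mass_\psi(S):\partial S=T\}.
\]

\begin{theorem}\label{thm2}
Assume \textup{(C1)--(C3)} and $2\le m\le n-1$. Every $m$-cycle $T$ in $M$ satisfies
\begin{equation}\label{fill}
\Fill_\psi(T)\le J\big(\Mass_\psi(T)\big).
\end{equation}
If $\Mass_\psi(T)=A(R)$ with $0<R\le R_*$, then equality holds if and only if $T$ bounds a disc $D$ with the following properties:
\begin{enumerate}
\item $D$ is the image under $\exp_o$ of the ball of radius $R$ in an $(m+1)$-plane of $T_oM$;
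\item the induced metric on $D$ is $dr^2+s(r)^2g_{\Sp^m}$, and $\psi=w(r)$ on $D$.
\end{enumerate}
\end{theorem}

Taking $m=n-1\ge 2$ gives $\Vol_\psi(E)\le J(\Area_\psi(\partial^*E))$ for bounded sets $E\subset M$ of finite perimeter. The function $J$ is optimal for every value of $a$, including on its linear part (Appendix~\ref{app}). So the comparison with centered balls at all volumes in Theorem~\ref{thm1} does not extend to the setting of Theorem~\ref{thm2}. Condition (C3) excludes some radial log-convex densities, such as those with asymptotically linear $w$, and we make no claim for them.

The main step is the following estimate for the weighted mean curvature vector $\vec H_\psi=\vec H-(\bn\psi)^\perp$. It requires neither embeddedness nor codimension one.

\begin{theorem}\label{thm3}
Assume \textup{(C1)--(C3)} and $2\le m\le n-1$. Let $\Sigma$ be a closed immersed $m$-dimensional submanifold of $M$, or more generally a nonzero integral $m$-varifold with compact support, whose weighted mean curvature vector is normal and satisfies $|\vec H_\psi|\le\Lambda$. Then the equation $h(R)=\Lambda$ has roots $R_-\le R_+$, and
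\[
\Area_\psi(\Sigma)\ge A(R_-),\qquad \operatorname{spt}\Sigma\subset\overline B_{R_+}(o).
\]
If $\Area_\psi(\Sigma)=A(R_-)$, then $\operatorname{spt}\Sigma\subset\partial B_{R_-}(o)$ and $\psi=w(R_-)$ on $\operatorname{spt}\Sigma$.
\end{theorem}

For instance, a closed immersed $\lambda$-self-expander in $\R^{m+1}$, $m\ge2$, has $|\lambda|\ge\sqrt{2m}$. Its weighted area is at least that of the smaller centered sphere with weighted mean curvature $|\lambda|$.

Without density, the sharp filling inequality in $\R^n$ is due to Almgren \cite{Alm}. The Cartan--Hadamard conjecture was proved recently, by Chen, Ghomi and Wang \cite{CGW} for $3\le n\le9$ and by OpenAI \cite{OA1} in all dimensions; see also Agnoletto, Da Silva, Nardulli and Resende \cite{ADNR}. The sharp filling inequality in CAT(0) spaces is in \cite{OA2}. Theorem~\ref{thm2} is the weighted counterpart of these results. As far as we know, it is new already for the anti-Gaussian density on $\R^n$ in codimension greater than one, and for hypersurfaces when $\psi$ is not radial.

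We follow Almgren \cite{Alm} and Kleiner \cite{Kl} in reducing the isoperimetric inequality to an estimate for an extremal cycle. We also use the sharp $L^2$ Michael--Simon inequality. For smooth submanifolds that inequality is known: it is due to Case and Mengesha \cite{CM} in $\R^n$ and to OpenAI in Cartan--Hadamard manifolds (see the account in \cite{ADNR}, which treats hypersurfaces). Our extremal cycles are singular, so we include a proof for varifolds. It rests on the balancing method of Hersch \cite{He}, Li--Yau \cite{LY} and Frank--Lieb \cite{FL}, and we claim no novelty for that method.

The new observation is that one should work with \emph{unweighted} averages. Let $R$ be the radius of the model sphere that has the same mean square of $|\vec H|$ as $\Sigma$. Testing the first variation with a radial field shows that $U\ge L(R)$ on average. Testing it with $\bn\psi$ then gives $h(R)\le\Lambda$. Finally, the Michael--Simon inequality and Jensen's inequality give $\Area_\psi(\Sigma)\ge A(R)$. No step uses symmetry.

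Section~\ref{s2} collects the comparison lemmas and computes the first variation of an extremal cycle. Section~\ref{s3} proves the Michael--Simon inequality for varifolds. Section~\ref{s4} contains the proofs of the three theorems. Appendix~\ref{app} lists admissible densities and shows that $J$ is optimal.

\section{Cartan--Hadamard manifolds with log-convex density}\label{s2}

Assume (C1)--(C3) and let $r=d(o,\cdot)$. We use the identities
\[
c=1+k^2L,\qquad s^2=2L+k^2L^2 .
\]
We also use two standard consequences of (C1). For every $z\in M$, the function $L_z=L(d(z,\cdot))$ is smooth and satisfies $\bn^2L_z\ge(1+k^2L_z)g$. If $Z$ is a normal Jacobi field along a unit speed geodesic with $Z(0)=0$, then $|Z(t)|/s(t)$ is nondecreasing.

For an integral $m$-varifold $\Sigma$ we denote the weight measure by $\mu$, the mass by $|\Sigma|$, and the tangential gradient by $\nabla$. The vectors $\vec H$ and $\vec H_\psi$ are defined by
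\begin{align}
\int\dv_\Sigma X\,d\mu&=-\int\langle\vec H,X\rangle\,d\mu,\label{fv}\\
\int\big(\dv_\Sigma X+\langle\bn\psi,X\rangle\big)e^\psi d\mu&=-\int\langle\vec H_\psi,X\rangle e^\psi d\mu\label{wfv}
\end{align}
for $C^1$ vector fields $X$. Replacing $X$ by $e^{-\psi}X$ in \eqref{wfv} shows that $\vec H=\vec H_\psi+(\bn\psi)^\perp$. We refer to \cite{All,Sim} for the standard facts about varifolds and currents.

\begin{lemma}\label{radial}
We have
\[
U\ge L(r),\qquad \partial_r\psi\ge w'(r),\qquad \bn^2\psi\ge\Phi'(U)(1+k^2U)\,g .
\]
\end{lemma}

\begin{proof}
Along a unit speed geodesic from $o$, the function $f=U-L$ satisfies $f''\ge k^2f$ and $f(0)=f'(0)=0$. The formula $f(t)=\int_0^ts(t-\tau)(f''-k^2f)(\tau)\,d\tau$ gives $f\ge0$ and $f'\ge0$. Hence $\partial_r\psi=\Phi'(U)\,\partial_rU\ge\Phi'(L)s=w'$. The last claim follows from $\bn^2\psi=\Phi'\,\bn^2U+\Phi''\,dU\otimes dU$.
\end{proof}

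\begin{lemma}\label{model}
Let $m\ge1$. There are radii $0<R_1<R_*$ with the following properties. The function $h$ decreases strictly on $(0,R_1]$, increases strictly on $[R_1,\infty)$, and tends to $\infty$ at both ends. The function $q$ increases strictly on $(0,R_*]$ and decreases strictly on $[R_*,\infty)$. Moreover $J$ is increasing and $J'(A(R))=1/h(R)$ for $0<R<R_*$.
\end{lemma}

\begin{proof}
By (C3), the function $s^2h'=-m+s^2\big(\Phi''(L)s^2+\Phi'(L)c\big)$ increases strictly from $-m$ to $\infty$. Also $h=mc/s+\Phi'(L)s$ tends to $\infty$ at both ends. This proves the claims about $h$.

Next, $Aq'=A-hV$ vanishes at $0$ and has derivative $-h'V$. So it increases on $(0,R_1]$ and then decreases to $-\infty$. Its unique positive zero is $R_*$. Finally, $V'/A'=1/h$.
\end{proof}

\begin{lemma}\label{cone}
Let $T$ be an $m$-cycle and let $C$ be the geodesic cone over $T$ with vertex $o$. Then
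\begin{equation}\label{coneineq}
\Fill_\psi(T)\le\Mass_\psi(C)\le\int q(r)\,e^\psi\,d\|T\|\le q(R_*)\,\Mass_\psi(T).
\end{equation}
\end{lemma}

\begin{proof}
We have $\partial C=T$. Let $\gamma$ be the unit speed geodesic from $o$ to a point $x$ at distance $r$. The radial contraction that takes $x$ to $\gamma(t)$ multiplies the lengths of vectors orthogonal to $\gamma$ by at most $s(t)/s(r)$. By Lemma~\ref{radial}, $\psi(\gamma(t))\le\psi(x)+w(t)-w(r)$. Thus the contribution of $x$ to $\Mass_\psi(C)$ is at most
\[
e^{\psi(x)}\int_0^r\Big(\frac{s(t)}{s(r)}\Big)^me^{w(t)-w(r)}\,dt=e^{\psi(x)}q(r).\qedhere
\]
\end{proof}

Let $\Pi$ be the nearest point projection onto $\overline B_\rho(o)$. It is $1$-Lipschitz and $\psi\circ\Pi\le\psi$, so it does not increase weighted mass. If $m=n-1$, then $\Pi$ takes the boundary of a bounded set $E$ to the boundary of $E\cap B_\rho(o)$, and $\Fill_\psi(\partial E)=\Vol_\psi(E)$.

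\begin{lemma}\label{variation}
Let $G$ be an increasing function. Suppose that $T\ne0$ maximizes
\[
\Fill_\psi-G\circ\Mass_\psi
\]
among the $m$-cycles supported in $\overline B_\rho(o)$, or among the boundaries of subsets of $B_\rho(o)$. If $G'(\Mass_\psi(T))=1/\Lambda>0$, then the varifold of $T$ has normal weighted mean curvature with $|\vec H_\psi|\le\Lambda$.
\end{lemma}

\begin{proof}
Let $\varphi_t$ be the flow of a smooth compactly supported field $X$, and let $\delta(X)$ be the left side of \eqref{wfv}. The cycles $T_t=(\Pi\circ\varphi_t)_\#T$ are competitors, and
\[
\Mass_\psi(T_t)\le\Mass_\psi\big((\varphi_t)_\#T\big)=\Mass_\psi(T)+t\,\delta(X)+o(t).
\]
The image under $\Pi$ of the current swept out by the flow has boundary $T_t-T$. Hence
\[
\Fill_\psi(T_t)\ge\Fill_\psi(T)-|t|\int|X^\perp|e^\psi d\mu-o(t).
\]
Maximality, used for both signs of $t$, gives $|\delta(X)|\le\Lambda\int|X^\perp|e^\psi d\mu$. The Riesz representation theorem now produces a bounded $\vec H_\psi$. The inequality then extends to all $X\in L^1(\mu)$, which shows that $\vec H_\psi$ is normal and $|\vec H_\psi|\le\Lambda$.
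\end{proof}

\section{A Sobolev inequality via the conformal metrics $\widehat g=\sigma^{-2}g$}\label{s3}

This section uses only (C1).

\begin{proposition}\label{willmore}
Let $m\ge2$, and let $\Sigma$ be a nonzero integral $m$-varifold with compact support in $M$, whose mean curvature vector is bounded and normal. Then
\begin{equation}\label{W}
\frac1{|\Sigma|}\int|\vec H|^2d\mu\ge m^2k^2+m^2\Big(\frac{|\Sp^m|}{|\Sigma|}\Big)^{2/m}.
\end{equation}
If $m\ge3$, put $p=\frac{2m}{m-2}$ and $b=\frac{m(m-2)}4$. Then for every smooth function $v$,
\begin{equation}\label{S}
\mathcal E(v):=\int\Big(|\nabla v|^2+\frac{m-2}{4m}\big(|\vec H|^2-m^2k^2\big)v^2\Big)d\mu\ \ge\ b\,|\Sp^m|^{2/m}\,\|v\|_{L^p(\mu)}^2 .
\end{equation}
\end{proposition}

For $z\in M$ and $\alpha>0$ define
\[
\sigma=\sigma_{z,\alpha}=\alpha+\beta L_z,\qquad\beta=\frac{1+k^2\alpha^2}{2\alpha},\qquad\widehat g=\sigma^{-2}g .
\]
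Writing $x=\exp_z(t\theta)$ with $|\theta|=1$, define also
\[
\omega(x)=\omega_{z,\alpha}(x)=\frac1{\sigma}\big(s(t)\,\theta,\ \alpha\,\partial_\alpha\sigma\big)\in T_zM\times\R .
\]

\begin{lemma}\label{conf}
\begin{enumerate}
\item $2\sigma\,\bn^2\sigma\ge\big(|\bn\sigma|^2+1+k^2\sigma^2\big)g$.
\item The map $\omega$ is a smooth embedding of $M$ into the unit sphere $\Sp^n$, and $\omega^*g_{\Sp^n}\le\widehat g$.
\item Let $\nu$ be a probability measure without atoms, supported in a closed geodesic ball $B$. Then $\int\omega_{z,\alpha}\,d\nu=0$ for some $z\in B$ and some $\alpha\in(0,\alpha_0]$, where $\alpha_0$ depends only on $B$ and $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\bn^2\sigma\ge(\beta+k^2(\sigma-\alpha))g$ and $|\bn\sigma|^2=2\beta(\sigma-\alpha)+k^2(\sigma-\alpha)^2$. The claim follows from $2\alpha\beta-k^2\alpha^2=1$.

(2) Since $\alpha\,\partial_\alpha\sigma=\sigma-L/\alpha$, we get $\sigma^2-(\alpha\,\partial_\alpha\sigma)^2=2L+k^2L^2=s^2$. So $\omega=(\sin\vartheta\,\theta,\cos\vartheta)$ with $\sin\vartheta=s/\sigma$ and $\cos\vartheta=1-L/(\alpha\sigma)$. Differentiating the last relation gives $d\vartheta/dt=1/\sigma$. Hence $\omega$ is an embedding, and
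\[
\omega^*g_{\Sp^n}=\sigma^{-2}\big(dt^2+s(t)^2g_{\Sp^{n-1}}\big)\le\widehat g
\]
by the Jacobi field comparison.

(3) We minimize $\mathcal B(z,\alpha)=\int\log\sigma_{z,\alpha}\,d\nu$ over $M\times(0,\infty)$. Projecting $z$ onto $B$ does not increase $\mathcal B$. Since $\mathcal B(z,\alpha)\ge\log\alpha$, comparison with $\alpha=1$ lets us restrict to $\alpha\le\alpha_0$. Choose $\delta>0$ such that every ball of radius $\delta$ has $\nu$-measure at most $1/4$. From
\begin{equation}\label{lower}
\sigma\ge\max\Big\{\alpha,\ \frac{d(z,\cdot)^2}{4\alpha}\Big\}
\end{equation}
we get $\mathcal B\ge\frac14\log\alpha+\frac34\log\frac{\delta^2}{4\alpha}$ for small $\alpha$, and this tends to $\infty$ as $\alpha\to0$. So a minimum exists. The gradient of $\sigma$ with respect to $z$ is $-\beta s(t)\theta$, so the equations for a critical point of $\mathcal B$ say that $\int\omega\,d\nu=0$.
\end{proof}

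Put $f=\log\sigma$. By Lemma~\ref{conf}(1), and because $\vec H$ is normal,
\begin{equation}\label{Q}
\tr_\Sigma\bn^2f+\langle\vec H,\bn f\rangle=\frac m2\big(\sigma^{-2}+k^2\big)-\frac{|\vec H|^2}{2m}+\frac{m-2}2|\nabla f|^2+Q,
\end{equation}
where
\[
Q\ge\frac1{2m}\big|\vec H+m(\bn f)^\perp\big|^2 .
\]
With respect to $\widehat g$, the varifold $\Sigma$ has weight measure $\widehat\mu=\sigma^{-m}\mu$, and its mean curvature has length $|\widehat H|=\sigma|\vec H+m(\bn f)^\perp|$.

Let $m\ge3$ and $u=\sigma^{(m-2)/2}v$. Expand $|\nabla u|^2$, apply \eqref{fv} to $v^2\bn f$, and use \eqref{Q}. The terms in $|\nabla f|^2$ cancel, and we obtain
\begin{equation}\label{ground}
\mathcal E(v)=\int\big(|\nabla u|_{\widehat g}^2+b\,u^2\big)d\widehat\mu+\frac{m-2}2\int Q\,v^2d\mu .
\end{equation}
Note also that
\[
|u|^p\,d\widehat\mu=|v|^p\,d\mu,\qquad u^2\,d\widehat\mu=\sigma^{-2}v^2\,d\mu,\qquad u^2|\widehat H|^2\,d\widehat\mu\le2m\,Qv^2\,d\mu .
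\]

\begin{proof}[Proof of Proposition~\ref{willmore}]
Let $m=2$. Integrating \eqref{Q} gives $\frac14\int(|\vec H|^2-4k^2)\,d\mu\ge\int\sigma^{-2}d\mu$. Choose $z$ to be a point where $\Sigma$ has an approximate tangent plane, and let $\alpha\to0$. In the coordinates $x=\exp_z(\alpha y)$ we have $\sigma/\alpha\to1+|y|^2/4$. So the lower limit of the right side is at least $\int_{\R^2}(1+|y|^2/4)^{-2}dy=4\pi$. This is \eqref{W}.

For $m\ge3$, inequality \eqref{W} is \eqref{S} with $v=1$. Let $Y$ be the infimum of $\mathcal E(v)$ over smooth $v$ with $\|v\|_{L^p(\mu)}=1$. We must show that $Y\ge b|\Sp^m|^{2/m}$.

Fix a closed ball $B$ containing $\operatorname{spt}\Sigma$, and embed a neighborhood of $B$ isometrically in a Euclidean space. There $\Sigma$ has bounded mean curvature. The monotonicity formula gives $\mu(B_t(x))\le Ct^m$ for all $x$ and $t$. By \eqref{ground}, $\mathcal E(v)$ controls $\int v^2d\mu$, and therefore also $\int|\nabla v|^2d\mu$. The classical Michael--Simon inequality for varifolds \cite[\S18]{Sim} then gives $Y>0$.

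\medskip\noindent\textbf{Step 1: Balancing.}
Take smooth $v_j>0$ with $\int v_j^p\,d\mu=1$ and $\mathcal E(v_j)\le Y+\varepsilon_j$, where $0<\varepsilon_j\to0$. Apply Lemma~\ref{conf}(3) to $v_j^p\mu$. This gives $z_j\in B$ and $\alpha_j\le\alpha_0$, with corresponding $\sigma_j,\omega_j,\widehat g_j,\widehat\mu_j,u_j,Q_j$. Each component $\omega_j^i$ is bounded by $1$ and has mean zero for $v_j^p\mu$. Hence, uniformly in $j$,
\[
\big\|v_j(1\pm\tau\omega_j^i)\big\|_{L^p(\mu)}^2=1+(p-1)\tau^2\int(\omega_j^i)^2v_j^p\,d\mu+O(\tau^3).
\]
Since $|\omega_j|=1$, we have $\sum_i\mathcal E(v_j\omega_j^i)=\mathcal E(v_j)+\int v_j^2|\nabla\omega_j|^2d\mu$. Apply the definition of $Y$ to the functions $v_j(1\pm\tau\omega^i_j)$, and sum over $i$ and both signs. With $\tau=\varepsilon_j^{1/3}$ we obtain
\[
\int v_j^2|\nabla\omega_j|^2d\mu\ge(p-2)Y-o(1).
\]
Now $p-2=m/b$, and $D_j:=m-\sigma_j^2|\nabla\omega_j|^2\ge0$ by Lemma~\ref{conf}(2). Therefore
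\[
Y-o(1)\le\frac bm\int v_j^2|\nabla\omega_j|^2d\mu\le b\int u_j^2\,d\widehat\mu_j\le\mathcal E(v_j)\le Y+o(1).
\]
Comparing with \eqref{ground}, we conclude that
\begin{equation}\label{limits}
\begin{gathered}
b\int u_j^2\,d\widehat\mu_j\to Y,\qquad\int Q_jv_j^2\,d\mu\to0,\\
\int\Big(|\nabla u_j|^2_{\widehat g_j}+u_j^2|\widehat H_j|^2+u_j^2D_j\Big)d\widehat\mu_j\to0 .
\end{gathered}
\end{equation}

\medskip\noindent\textbf{Step 2: Superlevel sets.}
Put $t_0=\big(Y/(b|\Sp^m|)\big)^{1/2}$. We claim that
\begin{equation}\label{claim}
\widehat\mu_j(\{u_j>t\})\to0\qquad\text{for every }t>t_0 .
\end{equation}
Suppose instead that these measures stay above a positive constant along a subsequence. Fix $t'\in(t_0,t)$. By the coarea formula there is $t_j\in(t',t)$ such that the restriction $\Sigma_j$ of $\Sigma$ to $\{u_j>t_j\}$ has total first variation, with respect to $\widehat g_j$, at most
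\[
\int_{\{u_j>t'\}}\Big(|\widehat H_j|+\frac2{t-t'}|\nabla u_j|_{\widehat g_j}\Big)d\widehat\mu_j .
\]
This tends to zero by \eqref{limits} and the Cauchy--Schwarz inequality. Passing to a subsequence, we may assume that $z_j$ and $\alpha_j$ converge, and that the $\widehat g_j$-masses of $\Sigma_j$ converge to a number $\mathfrak m$. By \eqref{limits},
\[
0<\mathfrak m\le\frac{Y}{b\,t'^2}<|\Sp^m| .
\]
We shall produce a stationary integral varifold of mass $\mathfrak m$ in $\Sp^n$. This is impossible, because the cone over it would be stationary in $\R^{n+1}$ with density $\mathfrak m/|\Sp^m|\in(0,1)$ at the vertex.

A conformal change whose factor is locally bounded in $C^1$, and bounded away from zero, preserves local bounds on mass and first variation. So Allard's compactness theorem for integral varifolds \cite{All} applies in the ambient Euclidean space in both of the following cases.

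\smallskip\noindent\emph{Case 1: $\lim\alpha_j>0$.} Then $\widehat g_j\to\widehat g$ and $\omega_j\to\omega$ smoothly on compact sets. A subsequence of $\Sigma_j$ converges to an integral varifold $\Sigma_\infty$ with compact support, which is stationary for $\widehat g$ and has mass $\mathfrak m$. The function $D_j$ is the $\widehat g_j$-trace, over the tangent plane, of the nonnegative form $\widehat g_j-\omega_j^*g_{\Sp^n}$. So \eqref{limits} shows that $\widehat g=\omega^*g_{\Sp^n}$ on almost every tangent plane of $\Sigma_\infty$.

Along any flow, the $\omega^*g_{\Sp^n}$-mass of $\Sigma_\infty$ is at most its $\widehat g$-mass, with equality at time zero. The two masses therefore have the same derivative at time zero. Hence $\omega_\#\Sigma_\infty$ is stationary in $\Sp^n$ and has mass $\mathfrak m$.

\smallskip\noindent\emph{Case 2: $\alpha_j\to0$.} Dilate by $\alpha_j^{-1}$ about $z_j$. The dilated manifolds converge smoothly on compact sets to $\R^n$, and $\widehat g_j$ converges to the round metric $(1+|y|^2/4)^{-2}|dy|^2$. A subsequence of the dilated $\Sigma_j$ converges to an integral varifold which is stationary in $\Sp^n\setminus\{\infty\}$. By \eqref{lower} and the bound $\mu(B_t)\le Ct^m$, summing over dyadic annuli gives
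\[
\widehat\mu_j\big(\{d(z_j,\cdot)\ge K\alpha_j\}\big)\le CK^{-m}.
\]
So the limit has mass $\mathfrak m$, and its mass in a ball of radius $\epsilon$ about $\infty$ is $O(\epsilon^m)$. Since $m>1$, a cutoff shows that it is stationary in all of $\Sp^n$. This proves \eqref{claim}.

\medskip\noindent\textbf{Step 3: Conclusion.}
Let $t_0<t<t_1$. Choose a smooth $\eta$ with $\eta=0$ on $(-\infty,t]$, $0\le\eta'\le1$, and $\eta'=1$ on $[t_1,\infty)$. By H\"older's inequality and \eqref{claim}, $\int\eta(u_j)^2d\widehat\mu_j\to0$. The function $\tilde v_j=\sigma_j^{-(m-2)/2}\eta(u_j)$ lies between $0$ and $v_j$. So \eqref{ground} and \eqref{limits} give $\mathcal E(\tilde v_j)\to0$. Since $Y>0$, it follows that $\int\eta(u_j)^p\,d\widehat\mu_j\to0$.

As $0\le u_j-\eta(u_j)\le\min\{u_j,t_1\}$, we obtain
\[
1=\int u_j^p\,d\widehat\mu_j\le t_1^{p-2}\int u_j^2\,d\widehat\mu_j+o(1).
\]
Letting $j\to\infty$ and then $t_1\to t_0$ gives $1\le t_0^{p-2}\,Y/b$. Since $(p-2)/p=2/m$, this says that $Y\ge b|\Sp^m|^{2/m}$.
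\end{proof}

\section{Proofs of Theorems 1.1--1.3}\label{s4}

We start with the area bound, from which the other two theorems follow.

\begin{proof}[Proof of Theorem~\ref{thm3}]
The vector $\vec H=\vec H_\psi+(\bn\psi)^\perp$ is bounded and normal, so Proposition~\ref{willmore} applies. Write $\av{F}=|\Sigma|^{-1}\int F\,d\mu$ for the unweighted average, and set $y=\av{|\vec H|^2}^{1/2}$. By \eqref{W}, $y>mk$. Define $R>0$ by $y=mc(R)/s(R)$. Then $y^2-m^2k^2=m^2/s(R)^2$, and \eqref{W} becomes
\begin{equation}\label{a1}
|\Sigma|\ge|\Sp^m|\,s(R)^m .
\end{equation}

\medskip\noindent\textbf{Step 1: The average of $U$.}
Let $X=\bn L_o/c(r)$, so that $|X|=s(r)/c(r)$. Hessian comparison gives $\dv_\Sigma X\ge m-k^2|X^\top|^2$. By \eqref{fv},
\[
m\le\av{k^2|X^\top|^2+|\vec H||X^\perp|}\le\av{k^2|X^\top|^2}+\frac m2+\frac{y^2}{2m}\av{|X^\perp|^2}.
\]
Since $y^2\ge m^2k^2\ge2mk^2$, we conclude that
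\[
\av{s(r)^2/c(r)^2}\ge\frac{m^2}{y^2}=\frac{s(R)^2}{c(R)^2}.
\]
The function $L$ is convex and increasing in the variable $\tau=s^2/c^2$. Indeed, it equals $k^{-2}\big((1-k^2\tau)^{-1/2}-1\big)$ if $k>0$, and $\tau/2$ if $k=0$. Jensen's inequality and Lemma~\ref{radial} give
\begin{equation}\label{a2}
\av U\ge\av{L(r)}\ge L(R).
\end{equation}

\medskip\noindent\textbf{Step 2: The bound $h(R)\le\Lambda$.}
We have
\[
\langle\vec H,\bn\psi\rangle=\langle\vec H,\vec H-\vec H_\psi\rangle\ge|\vec H|^2-\Lambda|\vec H|.
\]
So \eqref{fv} with $X=\bn\psi$, together with Lemma~\ref{radial}, yields
\[
0\ge m\av{\Phi'(U)(1+k^2U)}+y^2-\Lambda y .
\]
By (C3), the function $\Phi'(t)(1+k^2t)$ is convex and nondecreasing. By \eqref{a2}, the first term is therefore at least $m\,\Phi'(L(R))\,c(R)=y\,w'(R)$. Dividing by $y$, we get
\[
\Lambda\ge y+w'(R)=h(R).
\]
By Lemma~\ref{model}, the roots $R_-\le R_1\le R_+$ exist and $R_-\le R\le R_+$.

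\medskip\noindent\textbf{Step 3: The area.}
The function $e^\Phi$ is strictly convex and strictly increasing. By \eqref{a1} and \eqref{a2},
\[
\Area_\psi(\Sigma)=|\Sigma|\,\av{e^{\Phi(U)}}\ge|\Sp^m|\,s(R)^me^{w(R)}=A(R)\ge A(R_-).
\]
If equality holds, then $R=R_-$ and $U=L(R)$ almost everywhere. Since $L(r)\le U$, inequality \eqref{a2} then forces $r=R$ almost everywhere.

\medskip\noindent\textbf{Step 4: The support.}
Let $\chi$ be smooth and nondecreasing, zero on $[0,R_+]$ and positive beyond $R_+$. Use $X=\chi(r)\bn L_o$ in \eqref{wfv}. We have $\dv_\Sigma X\ge m\chi c$ and $\langle\bn\psi,X\rangle\ge\chi sw'$, so
\[
\int\chi(r)\,s(r)\,\big(h(r)-\Lambda\big)\,e^\psi d\mu\le0 .
\]
Since $h>\Lambda$ on $(R_+,\infty)$, the measure $\mu$ vanishes outside $\overline B_{R_+}(o)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Suppose that \eqref{fill} fails for some cycle. Then there are $\varepsilon,\rho>0$ such that
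\[
\mathcal F(T)=\Fill_\psi(T)-(1+\varepsilon)J(\Mass_\psi(T))
\]
has positive supremum over the $m$-cycles supported in $\overline B_\rho(o)$. By Lemma~\ref{cone}, $\mathcal F(T)>0$ implies $\Mass_\psi(T)<A(R_*)$. The Federer--Fleming compactness theorem therefore gives a maximizing sequence $T_j$ that converges in the flat norm to a cycle $T$.

Write $T_j-T=\partial S_j+Z_j$, where $S_j$ and $Z_j$ are supported in $\overline B_\rho(o)$ and have mass tending to zero. Each $Z_j$ is a cycle, so Lemma~\ref{cone} gives $\Fill_\psi(T_j-T)\to0$. Weighted mass is lower semicontinuous, so $T$ maximizes $\mathcal F$. In particular, $\Mass_\psi(T)=A(R)$ with $0<R<R_*$.

By Lemmas~\ref{model} and~\ref{variation}, $T$ has $|\vec H_\psi|\le\Lambda:=h(R)/(1+\varepsilon)$. Apply Theorem~\ref{thm3}. Since $h(R)>\Lambda$, either $R<R_-$ or $R>R_+$.
\begin{itemize}
\item If $R<R_-$, then $\Mass_\psi(T)\ge A(R_-)>A(R)$, a contradiction.
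\item If $R>R_+$, then $\operatorname{spt}T\subset B_R(o)$. As $q$ increases on $(0,R]$, Lemma~\ref{cone} gives $\Fill_\psi(T)\le q(R)A(R)=V(R)$. This contradicts $\mathcal F(T)>0$.
\end{itemize}
This proves \eqref{fill}.

\medskip\noindent\textbf{The equality case.}
Suppose that $\Mass_\psi(T)=A(R)$ and $\Fill_\psi(T)=V(R)$, with $0<R\le R_*$. We first show that $r=R$ on $\operatorname{spt}T$.

If $R=R_*$, this follows from \eqref{coneineq}. If $R<R_*$, then $T$ maximizes $\Fill_\psi-J\circ\Mass_\psi$, and Lemma~\ref{variation} gives $|\vec H_\psi|\le h(R)$. When $R\le R_1$, we have $R=R_-$, and the claim is the equality statement of Theorem~\ref{thm3}. When $R>R_1$, we have $R=R_+$, so $r\le R$ on $\operatorname{spt}T$. The claim then follows from \eqref{coneineq} and the strict monotonicity of $q$.

Consequently the first two inequalities in \eqref{coneineq} are equalities, and the cone $C$ minimizes weighted mass. Moreover, for $\|T\|$-almost every $x$, we have $\psi=w(r)$ along the segment from $o$ to $x$, and the radial contraction to radius $t$ scales the tangent plane of $T$ at $x$ by exactly $s(t)/s(R)$. In particular $T$ has unweighted mass $|\Sp^m|s(R)^m$. Letting $t\to0$, we see that the radial image $\widehat T$ of $T$ in the unit sphere of $T_oM$ has mass $|\Sp^m|$.

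The blow-up of $C$ at $o$ is the Euclidean cone over $\widehat T$. It is area-minimizing and has density one, so it is an $(m+1)$-plane with multiplicity one. Thus $C$ is a disc with properties (1) and (2).

Conversely, let $T$ bound such a disc. Map $M$ to the $n$-dimensional model space by normal coordinates at $o$, and then project orthogonally onto the totally geodesic $(m+1)$-plane that contains the image of the disc. Both maps are $1$-Lipschitz. Neither increases the density, since $\psi\ge w(r)$ and $w$ is increasing. By the constancy theorem, every filling of $T$ is sent to the model ball of radius $R$. Hence $\Fill_\psi(T)=V(R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
By scaling we may take $\kappa=1$. Conditions (C1)--(C3) hold with $k=0$, $U=\psi$ and $\Phi(t)=t$. With $m=n-1$ we have $h(r)=m/r+r$ and $R_1=\sqrt m$. Let $G=V\circ A^{-1}$ on $[0,\infty)$. We must prove that $\Vol_\psi(E)\le G(\Area_\psi(\partial^*E))$, and we may assume that $\Area_\psi(\partial^*E)$ is finite.

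We shall apply Theorem~\ref{thm3} to boundaries of sets that are extremal as in Lemma~\ref{variation}. This is legitimate also for $n=2$. Such a set is an almost minimizer of perimeter, so in the plane its boundary consists of finitely many closed $C^1$ curves \cite{Ta}. These curves have bounded curvature by Lemma~\ref{variation}. Fenchel's inequality $\int|\vec H|\,d\mu\ge2\pi$ then gives \eqref{W}. The only other use of $m\ge2$ in the proof of Theorem~\ref{thm3} is the inequality $y^2\ge2mk^2$, which is trivial for $k=0$.

\medskip\noindent\textbf{Step 1: Large radii.}
Let $R\ge\sqrt m$, and let $E$ be a bounded set whose boundary has $|\vec H_\psi|\le h(R)$. We claim that $\Vol_\psi(E)\le V(R)$, with equality only if $E=B_R$ and $\psi=|x|^2/2$ on $B_R$.

Put $\varphi=\sqrt{2\psi}$. Along rays from the origin, $\psi''\ge1$ and $\psi'\ge0$, so $(\psi')^2\ge2\psi$. Hence
\[
|\bn\psi|\ge\varphi,\qquad\partial_r\varphi\ge1,\qquad\varphi\ge r .
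\]
Let $\chi$ be smooth and nondecreasing, zero on $[0,R]$ and positive beyond $R$. Using $X=\chi(\varphi)\bn\psi$ in \eqref{wfv}, we get
\[
\int\chi(\varphi)\,\big(m+|\bn\psi|^2-h(R)|\bn\psi|\big)\,e^\psi d\mu\le0 .
\]
Where $\varphi>R$, the bracket equals $|\bn\psi|\big(h(|\bn\psi|)-h(R)\big)$, which is positive. So the boundary of $E$ lies in the convex set $K=\{\varphi\le R\}$, and hence so does $E$ up to a null set. On each ray, with $r_K$ the radius at which it leaves $K$,
\[
\int_0^{r_K}e^{\varphi^2/2}\,r^m\,dr\le\int_0^{r_K}e^{\varphi^2/2}\,\varphi^m\,\partial_r\varphi\,dr=\frac{V(R)}{|\Sp^m|}.
\]
Equality holds only if $\varphi=r$ on $[0,r_K]$. Integrating over the rays proves the claim.

\medskip\noindent\textbf{Step 2: Bounded sets.}
If the inequality fails for a bounded set, then for some $\varepsilon,\rho>0$ the functional
\[
\Vol_\psi(E)-(1+\varepsilon)\,G\big(\Area_\psi(\partial^*E)\big)
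\]
has positive supremum over the subsets of $B_\rho$. Since $G(a)\to\infty$ as $a\to\infty$, a maximizer $E$ exists. Write $\Area_\psi(\partial^*E)=A(R)$. Lemma~\ref{variation} gives $|\vec H_\psi|\le h(R)/(1+\varepsilon)$.

If $R\le\sqrt m$, then $R<R_-$, and Theorem~\ref{thm3} gives $A(R)\ge A(R_-)>A(R)$. If $R\ge\sqrt m$, then Step~1 gives $\Vol_\psi(E)\le V(R)$, so the functional is negative at $E$. Both cases are contradictory.

\medskip\noindent\textbf{Step 3: Unbounded sets.}
We have $e^{-\psi}\dv(e^\psi\partial_r)\ge r$. Apply the divergence theorem on $E\cap(B_{\rho'}\setminus B_\rho)$. Since $\Vol_\psi(E)<\infty$, we can let $\rho'\to\infty$ along radii for which $\int_{E\cap\partial B_{\rho'}}e^\psi\to0$. This gives, for almost every $\rho$,
\begin{equation}\label{trunc}
\Area_\psi\big(\partial^*(E\cap B_\rho)\big)\le\Area_\psi(\partial^*E)-\rho\,\Vol_\psi(E\setminus B_\rho).
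\end{equation}
The inequality for $E$ follows from Step~2 by letting $\rho\to\infty$.

\medskip\noindent\textbf{The equality case.}
Suppose that $\Vol_\psi(E)=V(R)$ and $\Area_\psi(\partial^*E)=A(R)$. The function $A\circ V^{-1}$ is Lipschitz near $V(R)$. So for large $\rho$, Step~2 bounds the left side of \eqref{trunc} below by $A(R)-C\,\Vol_\psi(E\setminus B_\rho)$, with $C$ independent of $\rho$. Taking $\rho>C$ shows that $E$ is bounded up to a null set.

Now Lemma~\ref{variation} gives $|\vec H_\psi|\le h(R)$. If $R\ge\sqrt m$, Step~1 completes the proof. If $R<\sqrt m$, then $R=R_-$, and the equality statement of Theorem~\ref{thm3} shows that $E=B_R$ and $\psi=R^2/2$ on $\partial B_R$. The nonnegative convex function $\psi-|x|^2/2$ then vanishes on $B_R$. The converse is immediate.
\end{proof}

\appendix
\section{Admissible densities and optimality}\label{app}

On every manifold satisfying (C1), the function $U=L(r)$ satisfies (C2) by Hessian comparison. Theorems~\ref{thm2} and~\ref{thm3} therefore apply to the following radial potentials. They include several of the examples considered in \cite{BX,JS}.
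\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{|c|c|c|}
\hline
\text{Sectional curvature}&\psi&\Phi(t)\\\hline
\le0&\kappa r^2/2,\ \ \kappa>0&\kappa t\\\hline
\le0&r^j,\ \ j\ge4&(2t)^{j/2}\\\hline
\le0&\cosh r&\cosh\sqrt{2t}\\\hline
\le-1&\cosh^jr,\ \ j=1\text{ or }j\ge2&(1+t)^j\\\hline
\end{array}
\]
For $k=0$, one obtains non-radial examples by adding to $U$ any smooth convex function that attains its minimum value $0$ at $o$.

\subsection{Optimality of $J$}
For $a\le A(R_*)$, the centered spheres of the model give equality in \eqref{fill}. Now let $a>A(R_*)$ and put $\tau=(a/A(R_*))^{1/m}>1$. On $\R^{m+1}$ consider the metric $dr^2+f^2g_{\Sp^m}$, where
\[
f''=(k^2+\eta)f,\qquad f(0)=0,\qquad f'(0)=1,
\]
and $\eta\ge0$ is smooth with compact support in $(0,\delta)$. We have $f''\ge k^2f$, and $f'^2-k^2f^2\ge1$ because this quantity is nondecreasing. So (C1) holds, and we take $U=L(r)$.

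Scale $\eta$ so that $f'(\delta)=\tau c(\delta)$. By convexity $f(\delta)\le\delta f'(\delta)$, and hence $f\to\tau s$ locally uniformly as $\delta\to0$. The weighted boundary area of the ball of radius $R_*$ then tends to $\tau^mA(R_*)=a$, and its weighted volume tends to $\tau^mV(R_*)=J(a)$. Thus $J$ cannot be replaced in Theorem~\ref{thm2} by any continuous function that is smaller at some point.

\end{document}
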